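\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hmargin=1in,vmargin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\calE}{\mathcal E}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title{Parallel spinors and stability of the Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every complete manifold of bounded geometry whose universal cover has a parallel spinor is dynamically stable under Ricci flow in $L^2\cap L^\infty$. Nothing is assumed about its ends or its deformations, and the size of the admissible perturbations depends only on the dimension and on the bounds for the geometry. The proof couples the flow to the heat equation for a spinor and uses the almost-orthogonality of different time scales in place of a spectral gap or Fredholm theory. It also shows that Ricci flow deforms $\mathrm{SU}(m)$-, $\mathrm{Sp}(m)$-, $G_2$- and $\Spin(7)$-structures whose torsion is small in a suitable scale-invariant sense to metrics of special holonomy.
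\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A Ricci-flat metric $g_0$ is a stationary solution of the \emph{Ricci flow}
$$\frac{\p g}{\p t}=-2\Ric(g).$$
It is \emph{linearly stable} if its Lichnerowicz Laplacian $L=\Delta+2\Rm$ is nonpositive on $L^2$, and \emph{dynamically stable} if all flows starting near $g_0$ stay near $g_0$ and converge. The main source of linearly stable metrics is special holonomy. If the universal cover has a parallel spinor, as it does for holonomy $\mathrm{SU}(m)$, $\mathrm{Sp}(m)$, $G_2$ or $\Spin(7)$, then $-L$ embeds in the square of a Dirac operator \cite{Wan91,DWW05}. This argument works on any complete manifold. Does a parallel spinor imply dynamical stability in comparable generality?

For closed manifolds the answer is yes. \v Se\v sum \cite{Ses06} showed that linear stability and integrability imply dynamical stability, and Haslhofer-M\"uller \cite{HM14} replaced these hypotheses by local maximality of Perelman's $\lambda$-functional. Metrics with parallel spinors satisfy these conditions \cite{DWW05,AKWW19}. The proofs use the discreteness of the spectrum of $L$, and the resulting neighborhood depends on $g_0$.

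On a noncompact manifold there is no spectral gap, and the known results depend on a model at infinity. Euclidean space is stable \cite{SSS08,KL12}. Deruelle-Kr\"oncke \cite{DK21} proved that linearly stable, integrable ALE spaces are stable in $L^2\cap L^\infty$. Kr\"oncke-Petersen \cite{KP20} obtained stability in $L^p\cap L^\infty$, $p<n$, for integrable ALE spaces with a parallel spinor. Deruelle-Ozuch \cite{DO21} gave an approach through a \L ojasiewicz inequality. Most recently, Stolarski-Waldron \cite{SW26} found a simpler proof of ALE stability by estimating the velocity of the flow directly, and their paper is our starting point. In both \cite{KP20} and \cite{SW26}, integrability remains a hypothesis when the holonomy is $\Spin(7)$. For special holonomy metrics with other types of ends, the results on general perturbations that we know of are linear or variational; see \cite{KO25} for ALF spaces and \cite[\S3.3]{ACCL26} for asymptotically conical ones.

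We answer the question for all manifolds of bounded geometry. Manifolds are assumed to be connected.

\begin{thm}\label{thm:main}
For each $n$ there are constants $\eps=\eps(n)>0$ and $C_k=C_k(n)$ with the following property. Let $(M^n,g_0)$ be a complete Riemannian manifold, and assume
\begin{enumerate}
\item $|\Rm(g_0)|\le1$ and $\inj(M,g_0)\ge1$, and
\item the universal cover of $(M,g_0)$ has a nonzero parallel spinor.
\end{enumerate}
If $g$ is a smooth metric with $\|g-g_0\|_{L^2\cap L^\infty(M,g_0)}\le\eps$, then there is a complete Ricci flow $g(t)$, $t\in[0,\infty)$, with $g(0)=g$. There is a diffeomorphism $\theta$, independent of $t$, such that for all $t\ge1$ and $k\ge0$,
\begin{equation}\label{eq:main}
\|\theta^*g(t)-g_0\|_{L^2\cap C^k(M,g_0)}+t\,\|\Ric(g(t))\|_{L^2\cap L^\infty(M,g(t))}\le C_k\|g-g_0\|_{L^2(M,g_0)}.
\end{equation}
As $t\to\infty$, the metrics $\theta^*g(t)$ converge in $L^2\cap C^k(M,g_0)$, for every $k$, to a Ricci-flat metric $g_\infty$. The universal cover of $g_\infty$ has at least as many linearly independent parallel spinors as that of $g_0$.
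\end{thm}

In particular the Ricci flow itself converges, with no time-dependent gauge. If $g$ has bounded curvature, then $g(t)$ is the unique complete solution with bounded curvature.

\begin{rmk}
After scaling, Theorem \ref{thm:main} applies to the following spaces and to their products:
\begin{itemize}
\item all ALE spaces with a parallel spinor, including those with holonomy $\Spin(7)$;
\item all asymptotically conical Calabi-Yau, $G_2$ and $\Spin(7)$ manifolds, such as those in \cite{BS89,CH13};
\item more generally, all Calabi-Yau manifolds with bounded curvature and Euclidean volume growth, such as the QALE spaces of \cite{Joy00};
\item hyperk\"ahler ALF, ALG and ALH spaces, and asymptotically cylindrical or ALC manifolds with a parallel spinor;
\item closed manifolds with a parallel spinor. Here the new point is that $\eps$ does not depend on the diameter or on the spectral gap.
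\end{itemize}
The theorem does not cover ends along which the injectivity radius tends to zero. On integrable ALE spaces, the results of \cite{KP20,SW26} allow more slowly decaying perturbations than ours. In the generality of Theorem \ref{thm:main}, however, the linearization of \eqref{eq:main} becomes false when $L^2$ is replaced by $L^p\cap L^\infty$ for any $p>2$; see \S\ref{ss:exponent}.
\end{rmk}

The difficulty is that, with no information on the spectrum of $L$, an $L^2$ perturbation yields only the decay $|\Ric|\lesssim 1/t$, which is not integrable in time. We use two observations. First, let a spinor $\psi$ evolve by the heat equation along the Ricci flow, and view $\Phi=\psi\otimes\psi$ as a differential form. Then
\begin{equation}\label{eq:intro}
\p_t\Phi=-d^*d\Phi+(\text{an exact form})+\nabla\psi*\nabla\psi,
\end{equation}
while $\p_t\Phi$ controls $\Ric$ and $d\Phi$ controls $\nabla\psi$ pointwise. No curvature term appears in \eqref{eq:intro}. Second, the exact or coexact forms which \eqref{eq:intro} produces at widely separated times are almost orthogonal in $L^2$, although the metric is moving. Their time integral therefore converges \emph{unconditionally}, and this gives
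$$\sup_{x\in M}\int_1^\infty|\Ric|(x,t)\,dt\le C\|g-g_0\|_{L^2}.$$
Here it is essential that the supremum is outside the integral. A refinement of this bound controls the motion of the metric well enough to prove the almost-orthogonality, so the argument closes.

The background metric enters this argument only by supplying a closed form near $\Phi$. We therefore also get an existence theorem. Let $H\subset \mathrm{SO}(n)$ be one of $\mathrm{SU}(n/2)$, $\mathrm{Sp}(n/4)$, $G_2$, $\Spin(7)$, with $n\ge4$. Fix a basis of homogeneous elements for the $H$-invariant forms on $\R^n$. An $H$-structure on $M$ then determines a metric $g$ and a finite collection of forms $\varphi_a$.

\begin{thm}\label{thm:H}
There is $\eps=\eps(n)>0$ with the following property. Let $M^n$ carry an $H$-structure whose metric $g$ is complete, with $|\Rm(g)|\le\ell^{-2}$ and $\inj(M,g)\ge\ell$ for some $\ell>0$. Suppose that there are closed forms $\varphi_a^0$ such that, for each $a$,
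\begin{equation}\label{eq:H}
\ell\,\|\nabla\varphi_a\|_{L^\infty}+\ell^{1-\frac n2}\|\nabla\varphi_a\|_{L^2}+\ell^{-\frac n2}\|\varphi_a-\varphi_a^0\|_{L^2}\le\eps.
\end{equation}
Then the complete, bounded-curvature Ricci flow starting from $g$ exists for all time and converges smoothly to a complete metric with holonomy contained in $H$.
\end{thm}

This is a parabolic counterpart of Joyce's perturbation theorems \cite[Theorems 11.6.1 and 13.6.1]{Joy00}, and it requires no compactness. For example, for the approximate $G_2$-structures of the generalized Kummer construction \cite{Joy96}, with Eguchi-Hanson spaces of size comparable to $\ell$, the left side of \eqref{eq:H} is $O(\ell^{1/2})$. So for small $\ell$, Ricci flow carries them to metrics with holonomy in $G_2$.

Integrability, which is a hypothesis in \cite{Ses06,DK21,KP20,SW26}, becomes a consequence in the following form. For deformation theories adapted to particular ends, see for example \cite{Leh21,FHN26}.

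\begin{cor}\label{cor:int}
Let $(M,g_0)$ be as in Theorem \ref{thm:main}. If $Lh=0$ and $\|h\|_{L^2}\le\eps(n)$, then there is a Ricci-flat metric $g_h$, whose universal cover has a nonzero parallel spinor, such that
$$\|g_h-g_0-h\|_{L^2\cap L^\infty}\le C(n)\|h\|_{L^2}^2.$$
\end{cor}

Several ingredients have precedents. Ammann-Weiss-Witt \cite{AWW16} introduced a flow of metrics and spinors, and Baldauf-Ozuch \cite{BO22} proved monotonicity of a spinorial energy along asymptotically Euclidean Ricci flows. Couplings of the Ricci flow to the harmonic flow of $H$-structures are studied in \cite{Dwi26,FFLMS26}. Lotay-Wei \cite{LW19} proved stability of the Laplacian flow at compact $G_2$-manifolds. The use of closed forms to remove obstructions is familiar from the Tian-Todorov theorem and from \cite{Joy00,Got04}. Section \ref{sec:abstract} adapts the dyadic argument behind Young's integral \cite{You36} and the idea of the Cotlar-Stein lemma. Our almost-orthogonality is different from that of \cite{SW26}, which concerns the kernel of $L$.

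Section \ref{sec:abstract} contains the almost-orthogonality estimates, for an arbitrary family of metrics. Section \ref{sec:prelim} sets up the spin geometry and derives \eqref{eq:intro}. Section \ref{sec:parabolic} gives the a priori estimates. Section \ref{sec:conv} proves a general convergence theorem and deduces Theorem \ref{thm:H}. Theorem \ref{thm:main} and Corollary \ref{cor:int} are proved in Section \ref{sec:stab}. The appendix collects standard estimates on bounded time intervals.

\section{Almost-orthogonality across time scales}\label{sec:abstract}

\subsection{Quadratic variation}

Let $(M^n,\bar g)$ be complete and let $I=[t_0,t_1]$ be a compact interval. We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the $L^2$ norm and inner product. For a bounded continuous function $V\ge0$ on $M\times I$, and for a path $u(t)$ of $L^2$ sections of a Euclidean vector bundle, define
$$[V]_I^2=\sup\sum_j\Big(\sup_{x\in M}\int_{s_j}^{s_{j+1}}V(x,t)\,dt\Big)^2,\qquad \{u\}_I^2=\sup\sum_j\|u(s_{j+1})-u(s_j)\|^2.$$
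The outer suprema are over all finite partitions $(s_j)$ of $I$. The quantity $[V]_J^2$ is superadditive in the interval $J$. Also $t\mapsto[V]_{[t_0,t]}$ is continuous, because Minkowski's inequality gives $[V]_{[t_0,t']}\le[V]_{[t_0,t]}+(t'-t)\sup V$ for $t<t'$.

\begin{lemma}\label{lem:chain}
If $u$ is an indefinite integral of $\dot u\in L^1(I;L^2)$, then
$$\int_I\int_MV|u|^2\le C[V]_I\Big(\sup_I\|u\|^2+\{u\}_I^2\Big),$$
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
Choose nested partitions $\mathcal P_m$ of $I$ into $2^m$ intervals, across each of which $[V]^2_{[t_0,t]}$ increases by $2^{-m}[V]_I^2$. By superadditivity,
$$\sup_M\int_JV\,dt\le2^{-m/2}[V]_I\qquad(J\in\mathcal P_m).$$
Let $u_m$ be the step function which on each $J\in\mathcal P_m$ equals the value of $u$ at the left endpoint. On such a $J$, the difference $u_{m+1}-u_m$ vanishes on the first subinterval of $\mathcal P_{m+1}$. On the second, it equals the increment of $u$ across the first. Hence
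$$\int_I\int_MV|u_0|^2\le[V]_I\|u(t_0)\|^2,\qquad\int_I\int_MV|u_{m+1}-u_m|^2\le2^{-m/2}[V]_I\{u\}_I^2.$$
Since $|u-u_m|\le\int_J|\dot u|\,dt$ on $J$, we also have
$$\int_I\int_MV|u-u_m|^2\le2^{-m/2}[V]_I\Big(\int_I\|\dot u\|\,dt\Big)^2\to0.$$
The lemma follows from the triangle inequality in $L^2(V\,d\mathrm{vol}\,dt)$.
\end{proof}

\subsection{Exact and coexact forms}

Suppose now that $I\subset[1,\infty)$, and that $g(t)$, $t\in I$, is a smooth family of metrics with
\begin{equation}\label{eq:setting}
\begin{gathered}
\Lambda^{-1}\bar g\le g(t)\le\Lambda\bar g,\qquad|\p_tg|\le\Lambda V,\qquad\inj(M,\bar g)\ge\Lambda^{-1},\\
|\Rm(\bar g)|+|\Rm(g(t))|+|\nabla^{\bar g}g(t)|\le\Lambda.
\end{gathered}
\end{equation}
Differential forms will take values in a Euclidean bundle $W$ with a fixed flat metric connection. Thus $d$ is independent of $t$, while $d^*$ and $\Box=dd^*+d^*d$ are taken with respect to $g(t)$. Norms of quantities at time $t$ refer to $g(t)$. Norms of time integrals, and balls $B_r(x)$, refer to $\bar g$. Constants in this subsection depend only on $n$, $\Lambda$ and the rank of $W$, and not on $I$.

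All families below are assumed to be measurable and bounded in $t$. By completeness, a form $Z$ in the $L^2$-domain of $\Box$ satisfies
$$\|dZ\|^2+\|d^*Z\|^2=(Z,\Box Z),\qquad\|d^*dZ\|^2+\|dd^*Z\|^2=\|\Box Z\|^2.$$

\begin{lemma}[Almost-orthogonality]\label{lem:orth}
There is $\eps_0>0$ such that the following holds if $[V]_I\le\eps_0$. Let $Z(t)$ be forms with $\|Z\|+t\|\Box Z\|\le b(t)$. Then for every interval $J\subset I$,
$$\Big\|\int_JdZ\,dt\Big\|+\Big\|\int_Jd^*Z\,dt\Big\|\le C\|b\|_{L^2(J)}.$$
\end{lemma}

\begin{proof}
Let $K$ be the smallest constant such that $\|\int_JdZ\|^2\le K\int_Jb^2$ for all $J\subset I$. It is finite because $\|dZ\|\le b$ and $I$ is bounded. Fix $J=[s,s']$, and set
$$A(t)=\int_s^tZ,\qquad F(t)=dA(t)=\int_s^tdZ.$$
Both $\sup_J\|F\|^2$ and $\{F\}_J^2$ are at most $CK\int_Jb^2$. So Lemma \ref{lem:chain} gives
\begin{equation}\label{eq:VF}
\int_J\int_MV|F|^2\le C\eps_0K\int_Jb^2.
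\end{equation}
Since $(F,dZ)=(A,d^*dZ)$, we have
$$\frac d{dt}\|F\|_{g(t)}^2\le C\,\frac{b(t)}t\int_s^tb+C\int_MV|F|^2.$$
Hardy's inequality gives
\begin{equation}\label{eq:hardy}
\int_J\frac{b(t)}t\int_s^tb(t')\,dt'\,dt\le2\int_Jb^2.
\end{equation}
Integrating over $J$, we find $\|F(s')\|^2\le C(1+\eps_0K)\int_Jb^2$. Thus $K\le C(1+\eps_0K)$, and $K\le2C$ if $\eps_0$ is small.

For $d^*Z$, define $K$ in the same way and put $F(t)=\int_t^{s'}d^*Z$. Then \eqref{eq:VF} holds again. Now $(F,d^*Z)=(dF,Z)$ and $dF=\int_t^{s'}dd^*Z$, so
$$-\frac d{dt}\|F\|_{g(t)}^2\le C\,b(t)\int_t^{s'}\frac{b(t')}{t'}\,dt'+C\int_MV|F|^2.$$
By Fubini's theorem, the integral of the first term is controlled by \eqref{eq:hardy}. We conclude as before.
\end{proof}

The hypothesis of Lemma \ref{lem:orth} is unchanged when $Z(t)$ is multiplied by an arbitrary sign depending on $t$. This lets us move a local norm inside the time integral. We also allow an integrable error.

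\begin{prop}\label{prop:abstract}
Assume \eqref{eq:setting} and $[V]_I\le\eps_0$. Let $Z(t)$ be forms in the domain of $\Box$ such that
\begin{equation}\label{eq:admissible}
\Box Z=\beta+d\eta_1+d^*\eta_2,\qquad\|Z\|+t\|\beta\|\le b(t),\qquad\|\eta_1\|+\|\eta_2\|\le q(t).
\end{equation}
Then for $Y=dZ$ and for $Y=d^*Z$, and for every interval $J\subset I$,
$$\Big\|\int_JY\,dt\Big\|+\sup_{x\in M}\int_J\|Y\|_{L^2(B_1(x))}\,dt\le C\big(\|b\|_{L^2(J)}+\|q\|_{L^1(J)}\big).$$
\end{prop}

\begin{proof}
At each time, set $Z'=(1+t\Box)^{-1}(Z+t\beta)$ and $Z''=Z-Z'$. Pairing the equation $(1+t\Box)Z''=t(d\eta_1+d^*\eta_2)$ with $Z''$ gives $\|dZ''\|^2+\|d^*Z''\|^2\le q^2$. So $Z''$ contributes at most $C\|q\|_{L^1(J)}$. By the spectral theorem, $\|Z'\|+t\|\Box Z'\|\le2b$.

It remains to treat $Y=dZ'$ or $d^*Z'$. Lemma \ref{lem:orth} bounds $\|\int_JY\|$. If $\alpha$ is a fixed $L^2$ form, we may apply that lemma to $Z'$ multiplied by the sign of $(Y,\alpha)_{\bar g}$. This gives
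\begin{equation}\label{eq:weak}
\int_J|(Y,\alpha)_{\bar g}|\,dt\le C\|\alpha\|\,\|b\|_{L^2(J)}.
\end{equation}
Next, $\|(d+d^*)Y\|\le2b/t$. The Bochner formula with a cutoff function and \eqref{eq:setting} then give
\begin{equation}\label{eq:H1}
\|Y\|_{H^1(B_2(x),\bar g)}\le C\big(b/t+\|Y\|_{L^2(B_3(x))}\big).
\end{equation}
Let $\kappa>0$. Cover $B_1(x)$ with bounded overlap by balls of radius comparable to $\kappa$. On each, trivialize the bundle by radial parallel transport for $\bar g$ and apply the Poincar\'e inequality. This produces at most $C_\kappa$ time-independent forms $\alpha_j$ of unit norm, with
\begin{equation}\label{eq:poincare}
\|Y\|_{L^2(B_1(x))}\le C_\kappa\sum_j|(Y,\alpha_j)_{\bar g}|+\kappa\|Y\|_{H^1(B_2(x),\bar g)}.
\end{equation}
The number $X=\sup_x\int_J\|Y\|_{L^2(B_1(x))}\,dt$ is finite. The ball $B_3(x)$ is covered by $C$ unit balls, and $\int_Jb/t\le\|b\|_{L^2(J)}$ because $J\subset[1,\infty)$. So \eqref{eq:weak}--\eqref{eq:poincare} yield $X\le C_\kappa\|b\|_{L^2(J)}+C\kappa X$. Now take $\kappa$ small.
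\end{proof}

\section{Geometric preliminaries}\label{sec:prelim}

\subsection{Spinor bundles}\label{ss:spinors}

We use local orthonormal frames $e_i$ and sum over repeated indices. Our curvature conventions are $R_{ijkl}=\langle R(e_i,e_j)e_k,e_l\rangle$ and $R_{jk}=R_{ijki}$, and $R$ is the scalar curvature.

\begin{defn}\label{def:spinor}
A \emph{spinor bundle} over $(M,g)$ is a real Euclidean vector bundle $S$ with a metric connection and the following structure:
\begin{enumerate}
\item a parallel, skew-symmetric Clifford action of $TM$, with $e_ie_j+e_je_i=-2\delta_{ij}$;
\item a parallel, symmetric involution $\gamma$ which anticommutes with each $e_i$.
\end{enumerate}
We require the curvature of $S$ to be $\Omega_{ij}=\frac14R_{ijkl}e_ke_l$. A section $\psi$ is \emph{even} if $\gamma\psi=\psi$ and \emph{odd} if $\gamma\psi=-\psi$.
\end{defn}

If $M$ is spin and $\Sigma$ is a sum of copies of its usual spinor bundle, then $\Sigma\oplus\Sigma$, with $e_i$ acting off-diagonally, is a spinor bundle with even part $\Sigma$. Definition \ref{def:spinor} also allows $M$ to be non-spin or non-orientable. Write $\Delta=\nabla_i\nabla_i$, and write $D=e_i\nabla_i$ for the Dirac operator on $S$ and on $T^*M\otimes S$. The usual identities hold \cite[\S II.8]{LM89}:
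\begin{equation}\label{eq:lich}
e_i\Omega_{ij}=\tfrac12R_{jk}e_k,\qquad D^2\psi=-\Delta\psi+\tfrac R4\psi,\qquad(D^2T)_j=-\Delta T_j+\tfrac R4T_j+2\Omega_{ij}T_i.
\end{equation}

Spinor bundles can be transported to other metrics, as in \cite{BG92}. Locally, the connection on $S$ is $\nabla^0+\frac14\omega_{kl}e_ke_l$. Here $\omega_{kl}=\langle\nabla e_k,e_l\rangle$, and $\nabla^0$ is a flat connection for which $\gamma$ and the $e_i$ are parallel. Let $u:(TM,g)\to(TM,g')$ be a bundle isometry. Let $ue_i$ act on $S$ as $e_i$ did, and replace $\omega_{kl}$ by the connection forms of $g'$ in the frame $ue_i$. This makes $S$ a spinor bundle over $(M,g')$.

\begin{lemma}\label{lem:ideal}
Suppose that the universal cover $\tilde M$ of $(M^n,g_0)$ has exactly $m\ge1$ linearly independent parallel spinors. Then $(M,g_0)$ has a spinor bundle $S$ of rank at most $2^n$ with an even parallel unit section $\psi_0$. If $S$ is transported to another metric $g'$ and has a $g'$-parallel section $\psi'$ with $|\psi'-\psi_0|\le c(n)$, then $(\tilde M,g')$ has at least $m$ linearly independent parallel spinors.
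\end{lemma}

\begin{proof}
Regard the holonomy algebra at $x$ as a subalgebra of $\mathfrak{spin}(T_xM)\subset\Cl(T_xM)$. Let $K_x\subset\Spin(T_xM)$ be the closure of the connected subgroup that it generates, and let $\pi_x\in\Cl(T_xM)$ be the Haar average of $K_x$. Then $\pi$ is even and parallel, $|\pi|\le1$, and $\pi\,\Omega_{ij}=0$. Every parallel spinor $\phi$ on $\tilde M$ satisfies $\pi\cdot\phi=\phi$, so $\pi\ne0$.

Let $S=\Cl(TM)\pi$, with left multiplication and the parity grading. This is a parallel subbundle of $\Cl(TM)$. Its curvature is $a\mapsto\Omega_{ij}a-a\Omega_{ij}=\Omega_{ij}a$, so it is a spinor bundle. Put $\psi_0=\pi/|\pi|$.

For a parallel spinor $\phi$ on $\tilde M$, the map $a\mapsto a\cdot\phi$ is parallel and commutes with Clifford multiplication. It therefore stays parallel when both bundles are transported to $g'$. Hence $\psi'\cdot\phi$ is $g'$-parallel. Since $\psi_0\cdot\phi=\phi/|\pi|$, the map $\phi\mapsto\psi'\cdot\phi$ is injective if $c(n)$ is small.
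\end{proof}

\subsection{Bispinors as differential forms}\label{ss:forms}

We recall a classical identification in a form which is valid in all dimensions. On $S\otimes S$ define
$$c_i=e_i\otimes1,\qquad\hat c_i=\gamma\otimes e_i\gamma,\qquad w_i=\tfrac12(\hat c_i+c_i),\qquad\iota_i=\tfrac12(\hat c_i-c_i).$$
The $c_i$ are skew and square to $-1$, the $\hat c_i$ are symmetric and square to $1$, and any two of these $2n$ operators anticommute. Thus $\iota_i=w_i^*$, and these operators obey the anticommutation relations of interior and exterior multiplication. Let $W=\bigcap_i\ker\iota_i$. It follows that
\begin{equation}\label{eq:ident}
\Lambda^*T^*M\otimes W\to S\otimes S,\qquad e^{i_1}\wedge\dots\wedge e^{i_k}\otimes v\mapsto w_{i_1}\cdots w_{i_k}v,
\end{equation}
is a parallel isometric isomorphism. For $k\ne l$, the operator
$$e_ke_l\otimes1+1\otimes e_ke_l=c_kc_l-\hat c_k\hat c_l=2(w_l\iota_k-w_k\iota_l)$$
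annihilates $W$. So $W$ is flat, and \emph{neither $W$ nor its connection changes when $S$ is transported to another metric}.

We use \eqref{eq:ident} to regard sections of $S\otimes S$ as $W$-valued forms. Then
$$D_+:=d+d^*=c_i\nabla_i,\qquad D_-:=d-d^*=\hat c_i\nabla_i,\qquad\Box=D_+^2=-D_-^2.$$
The parallel isometric involution $\Gamma=\gamma\otimes1$ satisfies $\Gamma w_i\Gamma=\iota_i$. Hence $\Gamma d\Gamma=-d^*$, and $\Gamma$ commutes with $\Box$. A symmetric 2-tensor $h$ acts on forms as the derivation
\begin{equation}\label{eq:rho}
\rho(h)=h_{ij}w_i\iota_j=\tfrac12\tr h+\tfrac12h_{ij}c_i\hat c_j.
\end{equation}

For an even section $\psi$ we fix the notation
\begin{equation}\label{eq:notation}
T=\nabla\psi,\qquad\sigma=D\psi,\qquad\xi=D\sigma,\qquad\Phi=\psi\otimes\psi,\qquad\tau=d\Phi.
\end{equation}
We call $T$ the \emph{torsion}. Since $\Gamma\Phi=\Phi$, we have $d^*\Phi=-\Gamma\tau$. The first identity in \eqref{eq:lich} gives
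\begin{equation}\label{eq:DT}
(DT)_j=\nabla_j\sigma+\tfrac12R_{jk}e_k\psi.
\end{equation}

\begin{lemma}\label{lem:torsion}
If $\frac12\le|\psi|\le1$, then $T=\mathcal A(\psi)\tau$ for a linear map $\mathcal A(\psi)$ which is a universal smooth function of $\psi$. In particular $C^{-1}|T|\le|\tau|\le C|T|$.
\end{lemma}

\begin{proof}
We have
\begin{equation}\label{eq:Dminus}
(1+\Gamma)\tau=D_-\Phi=T_j\otimes e_j\psi+\psi\otimes\sigma.
\end{equation}
The vectors $e_j\psi$ are orthogonal and have length $|\psi|$. Pairing the second factor of \eqref{eq:Dminus} with $|\psi|^{-2}e_j\psi$ gives $X_j=T_j+v_j\psi$, where $v_j=|\psi|^{-2}\langle\sigma,e_j\psi\rangle$. Then $e_kX_k=\sigma+v_ke_k\psi$, so $\langle e_kX_k,e_j\psi\rangle=2|\psi|^2v_j$. Therefore
$$T_j=X_j-\tfrac12|\psi|^{-2}\langle e_kX_k,e_j\psi\rangle\psi.\qedhere$$
\end{proof}

\subsection{The spinor heat equation along Ricci flow}\label{ss:heat}

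Let $g(t)$ be a Ricci flow. Transport $S$ along it using Uhlenbeck's frames, $\p_te_i=R_{ij}e_j$. We write $\nabla_t$ for the time derivative of components in these frames. The symbol $\p_t$ denotes the ordinary time derivative of a $W$-valued form, which commutes with $d$. Since the dual frame satisfies $\p_te^i=-R_{ij}e^j$, the two are related on forms by
\begin{equation}\label{eq:twoderivs}
\p_t=\nabla_t-\rho(\Ric).
\end{equation}
Let $\psi$ be an even solution of
\begin{equation}\label{eq:heat}
\nabla_t\psi=\Delta\psi.
\end{equation}

\begin{lemma}\label{lem:evol}
In the notation \eqref{eq:notation},
\begin{align}
\nabla_tT_j&=\Delta T_j-2\Omega_{ij}T_i=-(D^2T)_j+\tfrac R4T_j,\label{eq:Tevol}\\
(\nabla_t-\Delta)\sigma&=R_{ij}e_jT_i,\label{eq:sigmaevol}\\
(\nabla_t-\Delta)\xi&=D(R_{ij}e_jT_i)+R_{ij}e_j\nabla_i\sigma.\label{eq:xievol}
\end{align}
\end{lemma}

\begin{proof}
The variation of the Levi-Civita connection and the second Bianchi identity give
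$$(\p_t\omega_{kl})(e_j)=\nabla_lR_{jk}-\nabla_kR_{jl}=\nabla_iR_{ijkl}.$$
So for any section $\phi(t)$ of $S$,
\begin{align*}
\nabla_t\nabla_j\phi&=\nabla_j\nabla_t\phi+R_{jk}\nabla_k\phi+(\nabla_i\Omega_{ij})\phi,\\
\Delta\nabla_j\phi&=\nabla_j\Delta\phi+R_{jk}\nabla_k\phi+(\nabla_i\Omega_{ij})\phi+2\Omega_{ij}\nabla_i\phi.
\end{align*}
Subtracting and using \eqref{eq:lich} proves \eqref{eq:Tevol}. Multiplying the difference by $e_j$ gives
$$(\nabla_t-\Delta)D\phi=D(\nabla_t-\Delta)\phi+R_{ij}e_j\nabla_i\phi.$$
Apply this to $\phi=\psi$ and to $\phi=\sigma$.
\end{proof}

We write $T*T$ for any expression which is quadratic in $T$ with constant coefficients in the moving frame. Set
\begin{equation}\label{eq:Vdef}
V=|\Ric|+|\nabla_t\psi|,\qquad\zeta=\sigma\otimes\psi-\psi\otimes\sigma.
\end{equation}

\begin{prop}\label{prop:Phi}
There is a term $Q=T*T$ such that
\begin{align}
\p_t\Phi&=-\xi\otimes\psi-\psi\otimes\xi-\tfrac12R_{ij}\,e_i\psi\otimes e_j\psi\label{eq:Phi1}\\
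&=-d^*\tau-d(\Gamma\tau+2\zeta)+Q.\label{eq:Phi2}
\end{align}
If $\frac12\le|\psi|\le1$, then $C^{-1}V\le|\p_t\Phi|\le CV$, and
\begin{equation}\label{eq:secondorder}
V+|\xi|\le C(|DT|+|\nabla\sigma|),\qquad|D_+D_-\Phi|\le C(|DT|+|\nabla\sigma|+|T|^2).
\end{equation}
\end{prop}

\begin{proof}
Put
$$P=R_{ij}\,e_i\psi\otimes e_j\psi,\qquad A=\xi\otimes\psi+\psi\otimes\xi,\qquad B=\nabla_j\sigma\otimes e_j\psi+e_j\psi\otimes\nabla_j\sigma.$$
By \eqref{eq:lich}, $\nabla_t\psi=-\xi+\frac R4\psi$, so $\nabla_t\Phi=-A+\frac R2\Phi$. By \eqref{eq:rho}, $\rho(\Ric)\Phi=\frac R2\Phi+\frac12P$. Then \eqref{eq:twoderivs} gives \eqref{eq:Phi1}.

Let $\equiv$ denote equality modulo $T*T$. Since $\psi$ is even and $\sigma=e_jT_j$ is odd,
\begin{equation}\label{eq:table}
\begin{aligned}
D_+(\sigma\otimes\psi)&\equiv\xi\otimes\psi,&D_-(\sigma\otimes\psi)&\equiv-\nabla_j\sigma\otimes e_j\psi,\\
D_+(\psi\otimes\sigma)&\equiv e_j\psi\otimes\nabla_j\sigma,\qquad&D_-(\psi\otimes\sigma)&\equiv-\psi\otimes\xi.
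\end{aligned}
\end{equation}
Hence $2d\zeta=(D_++D_-)\zeta\equiv A-B$. By \eqref{eq:Dminus} and \eqref{eq:DT},
\begin{equation}\label{eq:DD}
d^*d\Phi-dd^*\Phi=D_+D_-\Phi\equiv(DT)_j\otimes e_j\psi+e_j\psi\otimes\nabla_j\sigma=B+\tfrac12P.
\end{equation}
Adding, we get $d^*\tau+d\Gamma\tau+2d\zeta\equiv A+\frac12P=-\p_t\Phi$. This is \eqref{eq:Phi2}.

Both factors of $A$ are even and both factors of $P$ are odd, so $A\perp P$. Moreover $|P|=|\psi|^2|\Ric|$ and $|A|^2\ge2|\psi|^2|\xi|^2$. Thus $|\p_t\Phi|$ is comparable to $|\Ric|+|\xi|$, which is comparable to $V$. Finally, \eqref{eq:secondorder} follows from \eqref{eq:DT} and \eqref{eq:DD}.
\end{proof}

\section{Parabolic estimates}\label{sec:parabolic}

\subsection{A priori assumptions}\label{ss:apriori}

Let $(M^n,g(0))$ be complete with $\inj\ge1$. Assume that its curvature is so small that Shi's solution $g(t)$ of the Ricci flow \cite{Shi89} exists on $[0,2]$, with $|\Rm|\le1$ there. Let $S$ be a spinor bundle of rank $N$, and let $\psi(0)$ be a smooth even unit section with
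$$\|T(0)\|_{L^2\cap L^\infty}\le\delta.$$
In this section and the next, constants depend only on $n$ and $N$ (and on $k$, if indicated), and $\delta$ is small.

Lemma \ref{lem:bernstein} provides a solution of \eqref{eq:heat}, with $|\psi|\le1$, for as long as the curvature stays bounded. It satisfies
\begin{equation}\label{eq:short}
\|\nabla^kT\|_{L^2\cap L^\infty}\le C_k\delta\,t^{-k/2},\qquad\|V\|_{L^2\cap L^\infty}\le C\delta\,t^{-1/2}\qquad(0<t\le2).
\end{equation}
Indeed, the first bound gives $|\psi(t)-\psi(0)|\le C\delta$, and the second then follows from \eqref{eq:secondorder}. By the same lemma, all derivatives of $T$ lie in $L^2\cap L^\infty$, uniformly on compact intervals of positive times. By \eqref{eq:DT}, so do those of $\Ric$ while $|\psi|\ge\frac12$. This justifies the integrations by parts below.

Let $t_1\ge2$, and write
$$I=[1,t_1],\qquad\bar g=g(1),\qquad\calE^2=\delta^2+\int_I\|T\|^2\,dt.$$
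We consider the following assumptions, where $\eps_1\in(0,1)$ is to be chosen.
\begin{enumerate}
\item[(A1)] On $M\times[0,t_1]$ we have $|\Rm|\le2$, $\frac12g(0)\le g(t)\le2g(0)$, $|\psi|\ge\frac12$ and $|T|\le1$.
\item[(A2)] On $M\times I$ we have $|\Ric|+|T|^2\le1/t$.
\item[(A3)] We have $[V]_I\le\eps_1$ and $\calE\le\eps_1$.
\end{enumerate}
Under (A1), the interior estimates of Lemma \ref{lem:interior} give, for $t\in I$,
\begin{equation}\label{eq:interior}
\|T(t)\|_{L^\infty}^2\le C\int_{t-\frac12}^t\|T\|^2,\qquad\big(V+|\nabla^k\Ric|\big)(x,t)\le C_k\int_{t-\frac12}^t\int_{B_1(x)}V.
\end{equation}
Integrating the second estimate in time and using \eqref{eq:short}, we get
\begin{equation}\label{eq:intRic}
\sup_M\int_I\big(V+|\nabla^k\Ric|\big)\,dt\le C_k\big([V]_I+\delta\big).
\end{equation}

\subsection{Energy estimates}

Define $f=d^*\tau-Q$. Applying $d$ to \eqref{eq:Phi2} gives
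\begin{equation}\label{eq:tauevol}
\p_t\tau=-df=-\Box\tau+dQ.
\end{equation}

\begin{prop}\label{prop:energy}
Assume \textup{(A1)} and \textup{(A2)}. Then for $t\in I$,
\begin{equation}\label{eq:decay}
t^{1/2}\|T\|_{L^2\cap L^\infty}+t\,\|V\|_{L^2\cap L^\infty}\le C\calE.
\end{equation}
Moreover, the functions
$$b(t)=\|T\|+t^{1/2}\|\xi\|+t\|\p_t\tau\|+t\|\nabla\xi\|,\qquad q(t)=\|T\|_{L^\infty}\|T\|$$
satisfy $\|b\|_{L^2(I)}\le C\calE$ and $\|q\|_{L^1(I)}\le C\calE^2$.
\end{prop}

\begin{proof}
Set
$$E_1=\|T\|^2+\|\sigma\|^2,\qquad E_2=\|DT\|^2+\|\nabla\sigma\|^2+E_1/t.$$
By \eqref{eq:Tevol} and \eqref{eq:sigmaevol},
$$\frac d{dt}E_1\le-2\|DT\|^2-2\|\nabla\sigma\|^2+C\int_M|\Ric||T|^2.$$
By (A2), this implies $\frac d{dt}(tE_1)+2tE_2\le CE_1$. Together with \eqref{eq:short}, we obtain
\begin{equation}\label{eq:level1}
\sup_I\,tE_1+\int_ItE_2\,dt\le C\calE^2.
\end{equation}

The forms $d^*d\Phi$ and $dd^*\Phi$ are $L^2$-orthogonal, so $\|d^*\tau\|\le\|D_+D_-\Phi\|$. Also $\|T*T\|^2\le CE_1/t$ by (A2). Hence \eqref{eq:secondorder} gives
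\begin{equation}\label{eq:E2}
\|V\|^2+\|\xi\|^2+\|d^*\tau\|^2+\|f\|^2\le CE_2.
\end{equation}
Pair \eqref{eq:xievol} with $\xi$ and integrate by parts. This gives
\begin{equation}\label{eq:xienergy}
\frac d{dt}\|\xi\|^2\le-2\|\nabla\xi\|^2+C\int_M|\Ric|\big(|T||\nabla\xi|+|\nabla\sigma|^2\big)\le-\|\nabla\xi\|^2+\frac CtE_2.
\end{equation}

To treat $f$, differentiate in time the identity $(d^*\tau,\alpha)=(\tau,d\alpha)$ for a fixed form $\alpha$, and then take $\alpha=f(t)$. By \eqref{eq:tauevol}, the result is
$$\big(\p_t(d^*\tau),f\big)\le-\|\p_t\tau\|^2+C\int_M|\Ric|\big(|\tau||\p_t\tau|+|d^*\tau||f|\big).$$
Lemma \ref{lem:torsion} and \eqref{eq:twoderivs} give $|\nabla_tT|\le C(|\p_t\tau|+V|T|)$, so
$$|\p_tQ|\le C|T|\big(|\p_t\tau|+V|T|\big).$$
Now use $|T|\le t^{-1/2}$, $|\Ric|\le t^{-1}$ and \eqref{eq:E2}. We find
\begin{align*}
\frac d{dt}\|f\|^2&\le-2\|\p_t\tau\|^2+\frac C{\sqrt t}\big(\|V\|+\|f\|\big)\|\p_t\tau\|+\frac Ct\big(\|V\|+\|d^*\tau\|+\|f\|\big)\|f\|\\
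&\le-\|\p_t\tau\|^2+\frac CtE_2.
\end{align*}
Add \eqref{eq:xienergy}, multiply by $t^2$, and integrate. By \eqref{eq:short}, \eqref{eq:level1} and \eqref{eq:E2},
\begin{equation}\label{eq:level2}
\sup_I\,t^2\big(\|f\|^2+\|\xi\|^2\big)+\int_It^2\big(\|\p_t\tau\|^2+\|\nabla\xi\|^2\big)\,dt\le C\calE^2.
\end{equation}
The bound for $b$ follows from \eqref{eq:level1}, \eqref{eq:E2} and \eqref{eq:level2}. By \eqref{eq:interior} we have $\int_I\|T\|_{L^\infty}^2\le C\calE^2$, which gives the bound for $q$.

Finally, $\|d\Gamma\tau\|=\|d^*\tau\|$, and \eqref{eq:table} gives
$$\|d\zeta\|\le\|D_+(\sigma\otimes\psi)\|+\|D_-(\psi\otimes\sigma)\|\le C(\|\xi\|+q).$$
Also $q\le C\calE/t$ by (A2) and \eqref{eq:level1}. So Proposition \ref{prop:Phi} yields $\|V\|\le C(\|f\|+\|\xi\|+q)\le C\calE/t$. This proves the $L^2$ bounds in \eqref{eq:decay}. The $L^\infty$ bounds follow from \eqref{eq:interior} and \eqref{eq:short}.
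\end{proof}

\subsection{Integrating the velocity}

For an interval $J\subset I$, put
$$\mu(J)=\|b\|_{L^2(J)}+\|q\|_{L^1(J)}.$$
Under (A1)--(A3), Proposition \ref{prop:energy} shows that nonoverlapping intervals $J_i\subset I$ satisfy
\begin{equation}\label{eq:musum}
\sum_i\mu(J_i)^2\le2\mu(I)^2\le C\calE^2.
\end{equation}

\begin{prop}\label{prop:velocity}
Assume \textup{(A1)--(A3)}, with $\eps_1$ sufficiently small. Then for every $J=[s,s']\subset I$,
\begin{align}
\Big\|\int_Jf\,dt\Big\|+\sup_{x\in M}\int_J\|V\|_{L^2(B_1(x))}\,dt&\le C\mu(J),\label{eq:velocity}\\
\|g(s')-g(s)\|&\le C\mu(J).\label{eq:gincrement}
\end{align}
\end{prop}

\begin{proof}
By \eqref{eq:intRic} and Lemma \ref{lem:integrate}, $|\nabla^{\bar g}g(t)|\le C$. By Lemma \ref{lem:interior}, the injectivity radius of $\bar g$ is bounded below. So \eqref{eq:setting} holds with $\Lambda=\Lambda(n,N)$, independent of $\eps_1$. Take $\eps_1\le\eps_0$.

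We claim that $\tau$, $\Gamma\tau$ and $\zeta$ satisfy \eqref{eq:admissible}, with $Cb$ and $Cq$ in place of $b$ and $q$. Indeed, \eqref{eq:tauevol} and \eqref{eq:table} give
\begin{align*}
\Box\tau&=-\p_t\tau+dQ,&\Box(\sigma\otimes\psi)&=D_+(\xi\otimes\psi)+D_+(T*T),\\
\Box\Gamma\tau&=-\Gamma\p_t\tau-d^*\Gamma Q,&\Box(\psi\otimes\sigma)&=D_-(\psi\otimes\xi)+D_-(T*T).
\end{align*}
By (A2), both $|D_+(\xi\otimes\psi)|$ and $|D_-(\psi\otimes\xi)|$ are at most $C(|\nabla\xi|+t^{-1/2}|\xi|)$. This proves the claim.

Proposition \ref{prop:abstract} therefore applies to $d^*\tau$, $d\Gamma\tau$ and $d\zeta$. Since $\|Q\|\le Cq$ and $V\le C|\p_t\Phi|$, formula \eqref{eq:Phi2} yields \eqref{eq:velocity}. It also yields $\|\Phi(s')-\Phi(s)\|\le C\mu(J)$.

It remains to pass from $\Phi$ to $g$. By \eqref{eq:Phi1},
$$R_{ij}=-2|\psi|^{-4}\langle\p_t\Phi,e_i\psi\otimes e_j\psi\rangle.$$
Thus $\p_tg=\Pi\,\p_t\Phi$, where $\Pi(t)$ is a bundle map built from $\psi$ and the moving frame. It satisfies $|\Pi|\le C$ and $|\p_t\Pi|\le CV$. With $F(t)=\Phi(t)-\Phi(s)$, we have
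$$g(s')-g(s)=\Pi(s')F(s')-\int_J(\p_t\Pi)F\,dt.$$
By the first inequality in \eqref{eq:musum}, applied to $J$, we have $\sup_J\|F\|+\{F\}_J\le C\mu(J)$. The Cauchy-Schwarz inequality and Lemma \ref{lem:chain} then give
$$\Big\|\int_JV|F|\,dt\Big\|^2\le[V]_J\int_J\int_MV|F|^2\le C\mu(J)^2.$$
This proves \eqref{eq:gincrement}.
\end{proof}

\section{Convergence for small torsion}\label{sec:conv}

\subsection{The convergence theorem}

\begin{thm}\label{thm:conv}
Given $n$ and $N$, there is $\delta_0>0$ with the following property. Let $(M^n,g)$ be complete, with $|\Rm|\le1$ and $\inj\ge1$. Let $\psi$ be a smooth even unit section of a spinor bundle $S$ of rank $N$. Suppose that there is a closed $W$-valued form $\Phi_0$ such that
\begin{equation}\label{eq:small}
\|\nabla\psi\|_{L^2\cap L^\infty}+\|\psi\otimes\psi-\Phi_0\|_{L^2}\le\delta\le\delta_0.
\end{equation}
Then the complete, bounded-curvature Ricci flow starting from $g$ exists for all time. It satisfies $|\Rm|\le C$ and $\|g(t)-g\|_{L^2\cap L^\infty}\le C\delta$ for all $t\ge0$, and
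\begin{equation}\label{eq:conv}
\sup_{t\ge1}\,t\,\|\Ric\|_{L^2\cap L^\infty}\le C\delta,\qquad\sup_M\int_1^\infty|\nabla^k\Ric|\,dt\le C_k\delta.
\end{equation}
As $t\to\infty$, it converges in $L^2\cap C^k(M,g(1))$, for every $k$, to a Ricci-flat metric $g_\infty$. The bundle $S$, transported to $g_\infty$, has a parallel section $\psi_\infty$ with $|\psi_\infty-\psi|\le C\delta$.
\end{thm}

\begin{proof}
After scaling $g$ up by a dimensional constant, we are in the situation of \S\ref{ss:apriori}.

\medskip\noindent\emph{Claim.} If $\eps_1=\eps_1(n,N)$ is sufficiently small, then (A1)--(A3) imply $\calE+[V]_I\le C\delta$.

\medskip\noindent\emph{Proof of claim.} Define
$$\chi(t)=\Phi(1)-\Phi_0-\int_1^tf.$$
Since $\Phi_0$ is closed, \eqref{eq:tauevol} shows that $d\chi=\tau$ at all times. By \eqref{eq:short} and \eqref{eq:small}, $\|\chi(1)\|\le C\delta$. By \eqref{eq:velocity} and \eqref{eq:musum},
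\begin{equation}\label{eq:chi}
\sup_I\|\chi\|+\{\chi\}_I\le C\calE.
\end{equation}
Since $(\chi,d^*\tau)=\|\tau\|^2$, we have
$$\frac d{dt}\|\chi\|^2_{g(t)}\le-2\|\tau\|^2+2(\chi,Q)+C\int_MV|\chi|^2.$$
Integrate over $I$. The term containing $Q$ contributes at most $C\calE\|q\|_{L^1(I)}\le C\calE^3$. By Lemma \ref{lem:chain} and \eqref{eq:chi}, the last term contributes at most $C[V]_I\calE^2$. Since $|T|\le C|\tau|$, we obtain
$$\calE^2\le C\delta^2+C\big(\calE+[V]_I\big)\calE^2\le C\delta^2+C\eps_1\calE^2.$$
So $\calE\le C\delta$ if $\eps_1$ is small.

For $J\subset[\frac12,t_1]$, let $\nu(J)=\sup_x\int_J\|V\|_{L^2(B_1(x))}\,dt$. By \eqref{eq:velocity}, \eqref{eq:musum} and \eqref{eq:short}, nonoverlapping intervals satisfy $\sum_i\nu(J_i)^2\le C\delta^2$. For $J\subset I$, the interior estimate \eqref{eq:interior} gives
$$\sup_M\int_JV\,dt\le C\int_0^{1/2}\nu(J-s)\,ds.$$
Minkowski's inequality now gives $[V]_I\le C\delta$.\hfill$\diamond$

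\medskip
Fix such an $\eps_1$. Under (A1)--(A3), the claim together with \eqref{eq:short}, \eqref{eq:intRic} and \eqref{eq:decay} gives
\begin{equation}\label{eq:improved}
\sup_M\int_0^{t_1}V\,dt\le C\delta,\qquad\sup_M\int_I|\nabla^k\Ric|\,dt\le C_k\delta,\qquad|T|\le\frac{C\delta}{\sqrt{1+t}},
\end{equation}
and $\|V\|_{L^2\cap L^\infty}\le C\delta/t$ on $I$. It follows that $|g(t)-g(0)|+|\psi(t)-\psi(0)|\le C\delta$. The first variation of the curvature has the form $\p_t\Rm=\nabla^2\Ric+\Ric*\Rm$, so also $|\Rm|\le1+C\delta$. If $\delta_0$ is small, all the inequalities in (A1)--(A3) are thus improved by a definite amount.

By \eqref{eq:short}, (A1)--(A3) hold for $t_1=2$ when $\delta_0$ is small. The flow can be continued as long as its curvature is bounded \cite{Shi89}, and the quantities in (A1)--(A3) depend continuously on $t_1$. Hence the flow is immortal, and (A1)--(A3) hold for every $t_1$. This proves \eqref{eq:conv}.

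We now have $b\in L^2(1,\infty)$ and $q\in L^1(1,\infty)$, with norms at most $C\delta$. By \eqref{eq:gincrement} and \eqref{eq:short}, $\|g(t)-g\|\le C\delta$, and $g(t)-g$ converges in $L^2$. By \eqref{eq:improved} and Lemma \ref{lem:integrate}, the metrics $g(t)$, $t\ge1$, are bounded in $C^k(M,\bar g)$ for each $k$. Interpolating on balls of a fixed radius, we see that they converge in each $C^k(M,\bar g)$. The limit $g_\infty$ is Ricci-flat by \eqref{eq:conv}.

By the first bound in \eqref{eq:improved}, Uhlenbeck's frames and $\psi(t)$ converge pointwise. The derivatives of the frames are locally uniformly bounded, by the second bound and Gr\"onwall's inequality. The derivatives of $\psi(t)$ are bounded by Lemma \ref{lem:interior}. So both converge in $C^\infty_{loc}$. Since $T\to0$, the limit $\psi_\infty$ is parallel.
\end{proof}

\subsection{Metrics of special holonomy}

\begin{proof}[Proof of Theorem \ref{thm:H}]
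Scale so that $\ell=1$. The group $H$ lifts to $\Spin(n)$, and there it is the common stabilizer of the spinors that it fixes (cf.\ \cite[\S\S IV.9--10]{LM89}). A basis of these spinors defines an even unit vector $s_0$, with stabilizer $H$, in a graded Clifford module $\mathbb S$ depending only on $H$. The $H$-structure induces a spin structure, a spinor bundle $S$ with fiber $\mathbb S$, and a section $\psi$ corresponding to $s_0$.

The derivative $\nabla\psi$ is a linear function of the intrinsic torsion of the $H$-structure. The common stabilizer of the forms $\varphi_a$ in $\mathfrak{so}(n)$ is the Lie algebra of $H$, so $|\nabla\psi|\le C\sum_a|\nabla\varphi_a|$. By \S\ref{ss:forms}, $\Spin(n)$ acts trivially on the fiber of $W$, so $W$ is trivial as a flat bundle. Since $s_0\otimes s_0$ is $H$-invariant, we have
$$\psi\otimes\psi=\sum_a\varphi_a\otimes v_a$$
for certain universal constant sections $v_a$ of $W$. Hence \eqref{eq:small} holds with $\Phi_0=\sum_a\varphi_a^0\otimes v_a$ and $\delta=C\eps$.

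Theorem \ref{thm:conv} gives a limit $g_\infty$ whose spin holonomy group fixes a vector in $\mathbb S$ within $C\eps$ of $s_0$. By the slice theorem for compact group actions, the stabilizer of such a vector is conjugate to a subgroup of $H$ when $\eps$ is small.
\end{proof}

\section{\texorpdfstring{$L^2$}{L2}-stability}\label{sec:stab}

\subsection{Stability of Ricci flow}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \eqref{eq:DT}, $g_0$ is Ricci-flat. Put $\delta=\|g-g_0\|_{L^2}$. Let $\hat g(t)$, $0\le t\le s$, be the Ricci-DeTurck flow given by Lemma \ref{lem:deturck}, so that
\begin{equation}\label{eq:smoothed}
\|\nabla^k(\hat g(t)-g_0)\|_{L^2\cap L^\infty}\le C_k\delta\qquad(s/2\le t\le s).
\end{equation}
The DeTurck vector field is smooth on $M\times[0,s]$ and is $O(t^{-1/2})$. Its negative therefore generates diffeomorphisms $\phi_t$, and $g(t)=\phi_t^*\hat g(t)$ is a complete Ricci flow with $g(0)=g$. Put $\theta=\phi_s^{-1}$, so that $\theta^*g(s)=\hat g(s)=:g_0+h$.

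Let $S$ and $\psi_0$ be as in Lemma \ref{lem:ideal}. Let $\Phi_0$ be the form which corresponds to $\psi_0\otimes\psi_0$ for the metric $g_0$. It is parallel, hence closed. Transport $S$ to $g_0+h$ by $u=(1+h)^{-1/2}$. For the new metric, $|\nabla\psi_0|\le C|\nabla h|$. The form $\Phi$ which now corresponds to $\psi_0\otimes\psi_0$ is the pullback of $\Phi_0$ by $(1+h)^{1/2}$, so $|\Phi-\Phi_0|\le C|h|$. By \eqref{eq:smoothed}, the left side of \eqref{eq:small} is at most $C\delta$.

The metric $g_0+h$ has curvature at most $C(n)$, and by \cite{CGT82} it has injectivity radius at least $c(n)$. After scaling by a dimensional constant, Theorem \ref{thm:conv} applies. It continues $\theta^*g(t)$ to all $t\ge s$ with uniformly bounded curvature, and it gives the convergence and the bound $\|\theta^*g(t)-g_0\|_{L^2}\le C\delta$. The statement about parallel spinors follows from Lemma \ref{lem:ideal}.

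On $[s/2,s]$ we have $\|\Ric\|_{L^2\cap L^\infty}\le C\delta$ by \eqref{eq:smoothed}. The Ricci tensor solves a linear parabolic equation with bounded coefficients. So this bound persists up to time $s+1$, and $|\nabla^k\Ric|\le C_k\delta$ on $[s,s+1]$. Together with \eqref{eq:conv}, this gives the decay of $\Ric$ in \eqref{eq:main}, as well as
$$\sup_M\int_s^\infty|\nabla^k\Ric|\,dt\le C_k\delta.$$
The $C^k$ bound in \eqref{eq:main} now follows from \eqref{eq:smoothed} and Lemma \ref{lem:integrate}.
\end{proof}

The flow just constructed satisfies $|\Rm|\le C/t$ for $t\le s$. If $g$ has bounded curvature, then so does the flow by \cite[Theorem 3.1]{Che09}, and it is the unique such solution by \cite{CZ06}.

\subsection{Integrable deformations}

\begin{proof}[Proof of Corollary \ref{cor:int}]
Interior elliptic estimates give $\|\nabla^kh\|_{L^2\cap L^\infty}\le C_k\|h\|_{L^2}$. Define $\Phi_0$ and $\Phi$ for the metrics $g_0$ and $g_0+h$ as in the previous proof. Then
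$$\Phi=\Phi_0+\tfrac12\rho(h)\Phi_0+\mathcal N,\qquad|\mathcal N|\le C|h|^2,\qquad|\nabla\mathcal N|\le C|h||\nabla h|.$$
The bundle map $h\mapsto\rho(h)\Phi_0$ is parallel. Parallel maps between tensor bundles commute with the Lichnerowicz Laplacians, which here are $-L$ and $\Box$. So $\rho(h)\Phi_0$ is an $L^2$ harmonic form, and hence is closed.

Thus $d\Phi=d\mathcal N$. By Lemma \ref{lem:torsion}, the torsion of $\psi_0$ for the metric $g_0+h$ is at most $C|h||\nabla h|$. So \eqref{eq:small} holds for the closed form $\Phi_0+\frac12\rho(h)\Phi_0$, with $\delta=C\|h\|_{L^2}^2$. Let $g_h$ be the limit of the Ricci flow starting from $g_0+h$, and apply Theorem \ref{thm:conv} and Lemma \ref{lem:ideal} as before.
\end{proof}

\subsection{The exponent \texorpdfstring{$2$}{2}}\label{ss:exponent}

Consider Stenzel's asymptotically conical Calabi-Yau metric on $T^*S^3$. It carries a primitive harmonic $(2,1)$-form whose norm is comparable to $r^{-3}$ at infinity \cite{KS00}. This form corresponds to a symmetric 2-tensor $h$ of the same size with $Lh=0$. Thus $h\in L^p\cap L^\infty$ for every $p>2$, but $h\notin L^2$.

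Let $h_r$ equal $h$ outside a ball $B_r$ and zero inside. Then $\|h_r\|_{L^p\cap L^\infty}\to0$ as $r\to\infty$. On the other hand, $e^{tL}h_r=h-e^{tL}(h-h_r)$. As $t\to\infty$, the last term converges in $L^2$, and hence uniformly, to an element of the finite-dimensional space $\ker_{L^2}L$. Therefore
$$\lim_{t\to\infty}\|e^{tL}h_r\|_{L^\infty}\ge\operatorname{dist}_{L^\infty}\big(h,\ker_{L^2}L\big)>0$$
for every $r$. So for $p>2$ the linearized Ricci-DeTurck flow is not uniformly bounded from $L^p\cap L^\infty$ to $L^\infty$. We make no claim here about the nonlinear flow.

\appendix

\section{Short-time and interior estimates}

The estimates in this appendix are standard. We state them in the form used above and recall the arguments.

\begin{lemma}\label{lem:bernstein}
Let $g(t)$, $0\le t\le t_1$, be a complete Ricci flow with $|\Rm|\le K$. Let $\psi(0)$ be a smooth even unit section of a spinor bundle, with $T(0)\in L^2\cap L^\infty$. Then \eqref{eq:heat} has a unique bounded solution. It is even and satisfies $|\psi|\le1$. For $p\in\{2,\infty\}$,
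$$\|\nabla^kT(t)\|_{L^p}\le C(n,k,K,t_1)\,t^{-k/2}\|T(0)\|_{L^p}.$$
\end{lemma}

\begin{proof}
We have $(\p_t-\Delta)|\psi|^2=-2|T|^2$. Solving Dirichlet problems on an exhaustion therefore gives an even solution with $|\psi|\le1$. It is unique by the maximum principle. By \eqref{eq:Tevol},
$$(\p_t-\Delta)|T|^2\le-2|\nabla T|^2+C|T|^2.$$
Let $\eta$ be a cutoff function with bounded gradient and Hessian. Then $\eta^2|T|^2+A|\psi|^2$ is a subsolution of the heat equation for large $A$, so $T$ is bounded.

Shi's estimates give $|\nabla^j\Rm|\le C_jt^{-j/2}$. Differentiating \eqref{eq:Tevol}, we find that for suitable $a_j>0$ the function $F_k=\sum_{j\le k}a_jt^j|\nabla^jT|^2$ satisfies $(\p_t-\Delta)F_k\le CF_k$. The same computation with cutoff functions shows that $F_k$ is bounded. So $F_k$ is at most $e^{Ct}$ times the bounded solution of the scalar heat equation with initial value $a_0|T(0)|^2$. The $L^1$ and $L^\infty$ bounds for that solution give the lemma.
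\end{proof}

\begin{lemma}\label{lem:interior}
Under assumption \textup{(A1)} of \S\ref{ss:apriori}, we have $\inj(M,g(t))\ge c$ and $|\nabla^k\Rm|+|\nabla^kT|\le C_k$ for $\frac12\le t\le t_1$. Moreover, \eqref{eq:interior} holds for $1\le t\le t_1$.
\end{lemma}

\begin{proof}
The metrics are uniformly equivalent to $g(0)$, so the volumes of unit balls are bounded below. The bound on the injectivity radius follows from \cite{CGT82}. The derivative bounds follow from Shi's estimates and the argument for Lemma \ref{lem:bernstein}, on time intervals of length $\frac12$.

By \eqref{eq:Tevol}, $T$ solves a homogeneous linear parabolic system with scalar principal part. By \eqref{eq:xievol} and the equation $(\nabla_t-\Delta)\Ric=\Rm*\Ric$, so does the pair $(\Ric,\xi)$. Here we use \eqref{eq:xievol} with $T$ and $\nabla T$ as coefficients. In normal coordinates and radial gauge on a ball of fixed radius, all coefficients are bounded in every $C^k$ on $[t-\frac12,t]$. For such a system, interior regularity bounds every derivative of a solution at $(x,t)$ by its $L^1$ norm on a backward parabolic cylinder of fixed size. Since $|\Ric|+|\xi|$ is comparable to $V$, this gives \eqref{eq:interior}.
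\end{proof}

\begin{lemma}\label{lem:integrate}
Let $g(t)$, $t_0\le t\le t_1$, be a Ricci flow. Suppose that $\int_{t_0}^{t_1}|\nabla^j\Ric|\,dt\le A\le A_0$ on $M$ for $0\le j\le k$. Then
$$\|g(t)-g(t_0)\|_{C^k(M,g(t_0))}\le C(n,k,A_0)A.$$
\end{lemma}

\begin{proof}
The case $k=0$ is immediate, and it shows that the metrics are uniformly equivalent. Let $\bar\nabla$ be the connection of $g(t_0)$, so that $\p_t\bar\nabla^kg=-2\bar\nabla^k\Ric$. If the derivatives of $g$ of order less than $k$ are bounded, then
$$|\bar\nabla^k\Ric|\le C\big(1+|\bar\nabla^kg|\big)\sum_{j\le k}|\nabla^j\Ric|.$$
The lemma follows by induction and Gr\"onwall's inequality.
\end{proof}

\begin{lemma}\label{lem:deturck}
There are $\eps(n)>0$ and $s=s(n)\in(0,1]$ with the following property. Let $(M^n,g_0)$ be complete and Ricci-flat, with $|\Rm|\le1$ and $\inj\ge1$. Let $g$ be a smooth metric with $\|g-g_0\|_{L^2\cap L^\infty}\le\eps$. Then there is a smooth Ricci-DeTurck flow $\hat g(t)=g_0+h(t)$ with reference metric $g_0$ on $[0,s]$, with $\hat g(0)=g$. It is uniformly equivalent to $g_0$, it satisfies $|\nabla^kh|\le C_kt^{-k/2}$, and
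$$\|\nabla^kh(t)\|_{L^2\cap L^\infty}\le C_k\|h(0)\|_{L^2}\qquad(s/2\le t\le s).$$
\end{lemma}

\begin{proof}
Since $g_0$ is Ricci-flat, $|\nabla^k\Rm(g_0)|\le C_k(n)$. By Simon's theorem \cite{Sim02}, a solution exists for a time $s(n)$, with $|h|\le C\eps$ and $|\nabla^kh|\le C_kt^{-k/2}$. It is smooth up to $t=0$ because $g$ is smooth. The equation has the form
\begin{equation}\label{eq:deturck}
\p_th=\hat g^{ab}\nabla_a\nabla_bh+\Rm(g_0)*h+\nabla h*\nabla h,
\end{equation}
where the contractions depend smoothly on $h$.

Let $\eta_r=\exp\big(-(\operatorname{dist}(\cdot,x_0)-r)_+\big)$. This function is integrable by the Bishop-Gromov inequality, and $|\nabla\eta_r|\le\eta_r$. Pair \eqref{eq:deturck} with $\eta_rh$ and integrate by parts. For small $\eps$ the terms of size $|h||\nabla h|^2$ are absorbed, and we get $\frac d{dt}\int\eta_r|h|^2\le C\int\eta_r|h|^2$. Letting $r\to\infty$ gives $\|h(t)\|_{L^2}\le C\|h(0)\|_{L^2}$.

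On $[s/4,s]$, we may regard \eqref{eq:deturck} as a homogeneous linear system for $h$ whose coefficients are bounded in every $C^k$. Interior estimates then complete the proof.
\end{proof}

\end{document}
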